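\documentclass[reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\varepsilon}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fc}{\mathfrak c}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!| #1|\!|\!|}
\newcommand{\la}{\lessapprox}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
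\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sB}{\mathsf B}
\newcommand{\sI}{\mathsf I}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sQ}{\mathsf Q}

\title{The upper critical dimension of random band matrices at the edge is eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the extreme eigenvectors of Hermitian Gaussian block band matrices of band width $W=L^\alpha$ on the torus $(\Z/L\Z)^d$. They have been predicted to undergo a localization--delocalization transition at $\alpha=(1-d/6)_+$, which would make six the upper critical dimension. We show that this prediction fails for $d=5,6,7$, and that the upper critical dimension is eight. Let
\[
\alpha_d=\max\Big\{1-\frac d6,\ \frac{8-d}{8+d},\ 0\Big\}.
\]
In every dimension, the extreme eigenvectors are completely delocalized if $\alpha>\alpha_d$. If $d\in\{5,6,7\}$ and $0<\alpha<\alpha_d$, the top eigenvector is localized, and its localization length is $W^{(8+d)/(8-d)+o(1)}$. This determines the critical exponent of the band width in all dimensions $d\ge5$. The proof is a renormalization argument, based on a stochastic flow that follows the true spectral edge without computing its position.
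\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A random band matrix (RBM) on the torus $\Z_L^d$ is a Hermitian matrix $H=(H_{xy})$ of size $N=L^d$ with independent centered entries, supported where $|x-y|$ is at most of the order of a band width $W$. If the variances in each row add up to one, its eigenvalue density tends to the semicircle law on $[-2,2]$. Decreasing $W$ leads from Wigner matrices to operators resembling the Anderson model \cite{And}. The basic problem is to find the band width at which the eigenvectors turn from extended to localized.

In the bulk of the spectrum much is now known. In dimension one the transition occurs at $W\approx L^{1/2}$ \cite{YauYin,ER,Dro}, and the localized and critical eigenvalue statistics have been identified \cite{FZ,GR}. In dimensions $d\ge2$, any polynomial band width gives delocalization \cite{YYY,DYYY2,DYYY3}; for $d=2$ a polylogarithmic one suffices \cite{LY}.

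The edge behaves differently. Sodin \cite{Sod} found a transition of the edge statistics at $W=L^{5/6}$ in dimension one. Liu and Zou \cite{LZ1} found it at $W=L^{1-d/6}$ for $d<4$, and proved edge universality for $d\ge4$ and $W\ge L^{1/3+\e}$; see also \cite{LZ2}. They proposed $L^{(1-d/6)_+}$ as the critical band width in general, and six as the critical dimension. Yang and Yin \cite{YangYin} proved that the edge eigenvectors are delocalized above $L^{1-d/6}$ for $d=1,2$. They suggested that the eigenvector transition occurs at this band width in every dimension, and pointed out that edge delocalization in high dimensions was open.

In this paper we locate the transition of the top eigenvector for the model of \cite{YangYin} in all dimensions $d\ge5$. It is not where it was expected. Define
\begin{equation}\label{alpha}
\alpha_d:=\max\Big\{1-\frac d6,\ \frac{8-d}{8+d},\ 0\Big\}.
\end{equation}
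We prove delocalization above $W=L^{\alpha_d}$ in every dimension, and localization below it for $d=5,6,7$.
\[
\begin{array}{c|cccccccc}
d&1&2&3&4&5&6&7&\ge8\\ \hline
(1-d/6)_+&5/6&2/3&1/2&1/3&1/6&0&0&0\\
\alpha_d&5/6&2/3&1/2&1/3&3/13&1/7&1/15&0
\end{array}
\]
Thus eight is the lowest dimension in which every polynomial band width is shown to delocalize the edge, and this property fails in dimensions five, six and seven. The number eight has a precedent in physics: Harris and Lubensky \cite{HL} obtained it, together with the correlation length exponent $1/4$, from a non-rigorous replica field theory for the Anderson model.

\subsection{The model and overview of main results}

\begin{definition}[Random band matrices]\label{def:model}
Fix $d\ge1$ and $\lambda>0$. Let $L=nW$ with $n\ge3$, and put $N=L^d$, $M=W^d$. Divide $\Z_L^d$ into cubes of side $W$, called blocks, indexed by $\T=(\Z/n\Z)^d$. Let
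\[
S_{ab}=\frac{\mathbf 1_{a=b}+\lambda^2\mathbf 1_{|a-b|=1}}{1+2d\lambda^2},\qquad a,b\in\T,
\]
where $|a-b|$ is the graph distance. The entries of the Hermitian matrix $H$ are independent up to symmetry. They are centered Gaussian, real on the diagonal and circularly symmetric off it, with $\mathbb E|H_{xy}|^2=S_{ab}/M$ for $x$ in block $a$ and $y$ in block $b$.
\end{definition}

We prove the following for $W\ge L^\alpha$, where $\alpha>0$ is fixed.
\begin{itemize}
\item {\bf Delocalization} (Theorem \ref{thm:deloc}). If $\alpha>\alpha_d$, all entries of the extreme eigenvectors are at most $N^{-1/2+o(1)}$. This is new for $d\ge3$.
\item {\bf Localization} (Theorem \ref{thm:loc}). If $d\in\{5,6,7\}$ and $W\le L^{\alpha_d}$, the top eigenvector lives on a single ball of radius $W^{(8+d)/(8-d)+o(1)}$, and on no substantially smaller ball.
\item {\bf Local law outside the spectrum} (Theorem \ref{thm:law}). We describe the resolvent down to the smallest distance from the true edge at which it is spatially homogeneous.
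\end{itemize}
We do not prove localization for $d\le4$, and we do not study local eigenvalue statistics. Our bound on the $k$-th eigenvector is optimal only for $k=N^{o(1)}$.

\subsection{Difficulties and new ideas}

The exponent \eqref{alpha} has a simple heuristic explanation, in the spirit of the Harris criterion \cite{Har}. At distance $\xi^{-4}$ from the edge, the resolvent has a correlation length of $\xi$ blocks. A cube of that side contains $M\xi^{d-6}$ eigenvalues within $\xi^{-4}$ of the edge. Requiring this number to be large for all $\xi\le n$ gives $W\gg L^{1-d/6}$. But there is a second requirement. The mean of the diagonal entries of $H$ over the cube shifts the local edge by about $M^{-1}\xi^{-d/2}$, and this must be smaller than $\xi^{-4}$. For $d>4$ this is the stronger condition, and it gives $W\gg L^{(8-d)/(8+d)}$.

The main obstacle to a proof is that the edge is not at $2$. Its position has an expansion in powers of $M^{-2}$, while for $d\ge8$ we must work at a distance from it that is an arbitrarily high power of $M^{-1}$. Deterministic characteristics, as used in \cite{YauYin,YangYin}, lose track of the edge. Along the random characteristics of von Soosten and Warzel \cite{vSW} the resolvent is a martingale, but the spectral parameter ends up as a rough random potential, which is too large to be removed.

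We add to the random characteristic a martingale that cancels this potential while it is being created. The resulting flow stays close to the interpolation between a Gaussian matrix and its free model used by Bandeira, Boedihardjo and van Handel \cite{BBvH}. The key fact is that its It\^o correction is small \emph{in operator norm}, relative to the current spectral gap. This follows from an $\ell^3$ bound on the blocks of the resolvent. The correction can therefore be absorbed at each scale, and no expansion is needed. What remains is a potential with a short range of dependence. Averaging it over the next scale produces the exponent $4-d/2$.

As in the bulk analysis of Lai and Yang \cite{LY} (see also \cite{FYY}), we close the estimates with operator and Hilbert--Schmidt norms of resolvent blocks, without long resolvent loops. The cancellation in Lemma \ref{lem:prop}(3) plays the role of the sum-zero property of \cite{YauYin}.

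For localization, we stop just before the potential becomes strong. For $d>4$ all other errors are then much smaller than the potential, so the remaining problem is a deterministic nonlinear equation. We control it by Farina's argument for stable solutions of the Lane--Emden equation \cite{Far}. The outcome is a Combes--Thomas type estimate \cite{CT} with decay rate $\omega^{1/4}$, in place of $\omega^{1/2}$, at distance $\omega$ from the spectrum.

\subsection*{Organization of the remaining text}
Section \ref{sec:main} states the results and derives the direct consequences of the local law. Section \ref{sec:tools} introduces the flow and the propagators. Section \ref{sec:ind} sets up an induction on scales and carries out its first step. Section \ref{sec:flow} completes the induction. Section \ref{sec:loc} proves localization.

Constants $c,C$ do not depend on $N$ or $W$. An event holds with high probability (w.h.p.) if its probability is at least $1-N^{-D}$ for every fixed $D$ and large $N$. Following \cite{EKY}, $X\prec Y$ means that $|X|\le N^\e Y$ w.h.p.\ for each fixed $\e>0$, uniformly in all indices. A quantity is \emph{negligible} if it is $O(N^{-D})$ for every $D$.

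Let $I_a$ be the projection onto block $a$. For an $N\times N$ matrix $F$ we write $F_{ab}=I_aFI_b$ and $\av F_a=M^{-1}\Tr F_{aa}$. The norms $\|F\|$, $\|F\|_{\HS}$ and $\|F\|_p$ are the operator, Hilbert--Schmidt and Schatten norms. A function $f$ on $\T$ is identified with the matrix $\sum_af_aI_a$. Inequalities between Hermitian $N\times N$ matrices are in the sense of forms. Those between functions or kernels on $\T$ are entrywise. For a kernel $A$ on $\T$, let $\nn A_\gamma$ be the largest row or column sum of $e^{\gamma|a-b|}|A_{ab}|$, and $\nn A=\nn A_0$. These norms are submultiplicative. We say that $F$ \emph{has range} $r$ if
\[
\|F_{ab}\|\le N\exp\big(-|a-b|(\log N)^2/r\big)\quad\text{for all }a,b.
\]
Balls in $\T$ are denoted by $B(a,r)$.

\section{Main results}\label{sec:main}

Let $\lambda_1\ge\dots\ge\lambda_N$ be the eigenvalues of $H$, with unit eigenvectors $\mathbf u_1,\dots,\mathbf u_N$. Since $H$ and $-H$ have the same law, we only discuss the upper edge.

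\begin{theorem}[Delocalization]\label{thm:deloc}
Let $d\ge1$ and $W\ge L^\alpha$ for a constant $\alpha>\alpha_d$. Then $\|\mathbf u_k\|_\infty^2\prec k/N$, uniformly in $k$.
\end{theorem}

\begin{theorem}[Localization]\label{thm:loc}
Let $d\in\{5,6,7\}$ and $L^\alpha\le W\le L^{\alpha_d}$ for a constant $\alpha>0$. Put $L_c=W^{(8+d)/(8-d)}$.
\begin{enumerate}
\item[(i)] For every $\e>0$ there is $c>0$ such that, for every $D$ and large $N$,
\[
\PP\Big(\exists x_0:\ \sum_{|x-x_0|\ge N^\e L_c}|\mathbf u_1(x)|^2\le N^{-D}\Big)\ge1-N^{-c}.
\]
\item[(ii)] Uniformly in $x_0$ and $r\ge W$, we have $\sum_{|x-x_0|\le r}|\mathbf u_1(x)|^2\prec(r/L_c)^{d/2}$.
\item[(iii)] The distance from $\lambda_1$ to its median is $\prec W^{-8d/(8-d)}$.
\end{enumerate}
\end{theorem}

If $W=L^\alpha$ with $\alpha<\alpha_d$, then $L_c=L^{\alpha/\alpha_d}$ is smaller than $L$ by a power of $L$. So the two theorems show that $\alpha_d$ is the critical exponent for every $d\ge5$.

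To state the local law, define for $\tau>0$
\begin{equation}\label{scales}
\xi=\tau^{-1/2},\qquad \ell=\min(\xi,n),\qquad q=1+\tau^{-3}\ell^{-d},\qquad \rho(\tau)=\frac{q+\ell^{4-d/2}}{M}.
\end{equation}
The two terms of $\rho$ correspond to the two requirements described in the introduction.

\begin{theorem}[Local law outside the spectrum]\label{thm:law}
Let $d\ge1$ and fix $\fc>0$. Suppose that $0<\mu\le N^{-\fc}$ and $\rho(\mu)\le N^{-\fc}$. There is a real random variable $E_\mu$, deterministic if $\mu\ge n^{-2}$, such that w.h.p.\ $H<E_\mu$ and the following holds. The resolvent $G=(E_\mu-H)^{-1}$ has range $\prec\mu^{-1/2}$ and norm $\prec\mu^{-2}$. With $T_{ab}=M^{-1}\|G_{ab}\|_{\HS}^2$,
\[
\mu\nn{T-(1+\mu-S)^{-1}}+\|\mu^3\av{G^3}-1\|_\infty\le N^{-\fc/3}.
\]
\end{theorem}

\begin{proof}[\bf Proof of Theorem \ref{thm:deloc}]
In Theorem \ref{thm:law} we have $\av{G^2}=T1\le2/\mu$ and $\Tr G^3\ge N\mu^{-3}/2$. The eigenvalues of $G$ below $(8\mu^2)^{-1}$ contribute at most $N\mu^{-3}/4$ to $\Tr G^3$. Since $\|G\|\prec\mu^{-2}$, it follows that
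\begin{equation}\label{count}
N\mu^3\prec\#\{k:\ E_\mu-8\mu^2\le\lambda_k<E_\mu\}.
\end{equation}
For these $k$, the identity $\mathbf u_k=(E_\mu-\lambda_k)G\mathbf u_k$ gives $\|I_a\mathbf u_k\|^2\le64\mu^4M\av{G^2}_a\le128M\mu^3$. The law of $H$ is invariant under block diagonal unitary conjugations. Hence the direction of $I_a\mathbf u_k$ is uniform up to a phase, and $\|\mathbf u_k\|_\infty^2\prec\mu^3$.

The condition $\alpha>\alpha_d$ says that $M\ge N^c\max(1,n^{6-d},n^{4-d/2})$ for some $c>0$. So $\rho(\mu)\le3N^{-c}+(N\mu^3)^{-1}$. We may therefore take $\mu^3=N^{-1+j\e}$ for any fixed $\e>0$ and each integer $1\le j<1/\e$. This gives $\|\mathbf u_k\|_\infty^2\le N^{3\e}k/N$ w.h.p.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:loc}(ii) and (iii)]
Put
\begin{equation}\label{muc}
\xi_c=M^{2/(8-d)}=L_c/W\le n,\qquad \mu=\xi_c^{-2}N^{\e_1},
\end{equation}
with a small $\e_1>0$. Then $\rho(\mu)\le CN^{-\e_1(2-d/4)}$, and $E_\mu$ is deterministic. By \eqref{count}, $\lambda_1\in[E_\mu-8\mu^2,E_\mu]$ w.h.p. This proves (iii).

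For a ball $B\subset\T$, the matrix $V=M^{-1}|B|^{-1/2}\mathbf 1_B$ is a shift of $H$ with bounded Cameron--Martin norm. So $H+V<E_\mu$ w.h.p., simultaneously for all balls. Testing with $\mathbf u_1$ gives
\[
\|\mathbf 1_B\mathbf u_1\|^2\le8\mu^2M|B|^{1/2}=8N^{2\e_1}(|B|/\xi_c^d)^{1/2}.
\]
This proves (ii).
\end{proof}

\section{Main tools}\label{sec:tools}

\subsection{Flows}

Let $(H_t)_{0\le t\le1}$ be the Hermitian Brownian motion with $H_0=0$ and $H_1=H$, and let $\mathcal F_t$ be its filtration. Its It\^o rules are
\begin{equation}\label{ito}
\dd H\,F\,\dd H=S\av F\,\dd t,\qquad \Tr(F\,\dd H)\,\dd H=M^{-1}\sum_{a,b}S_{ab}F_{ab}\,\dd t.
\end{equation}
Our spectral parameter is a real \emph{function} $z$ on $\T$. If $z>H_t$, we set
\[
G=G_t(z)=(z-H_t)^{-1},\quad g=\av G,\quad h=\av{G^2},\quad T_{ab}=M^{-1}\|G_{ab}\|_{\HS}^2,\quad \zeta=z+(1-t)Sg.
\]
The kernel $T$ is the $2$-$G$ loop. It is symmetric and positive semidefinite, with $Tf=\av{GfG}$ and $T1=h$, and $-T$ is the derivative of $g$ in $z$. The function $\zeta$ predicts the value of the spectral parameter at time $1$. We shall use the convexity of the inverse: for $G,G'>0$ and $F=G'^{-1}-G^{-1}$,
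\begin{equation}\label{convex}
G'-G+GFG=GFG'FG\ge0.
\end{equation}

\begin{definition}[Compensated flow]\label{def:flow}
Let $\Pi$ be a power of $S$. Put
\[
\cA=(1-u)S(1-\Pi),\qquad \cL=\cA(1-T\cA)^{-1},\qquad \dd\cM=\av{G\,\dd H\,G},\qquad \dd V=\cL\,\dd\cM,
\]
where $G=G_u(z_u)$. The flow is the solution of $\dd z_u=Sg\,\dd u-\dd V$.
\end{definition}

The coefficients are smooth as long as $z_u>H_u$ and $1-T\cA$ is invertible. Put $Y=H+V$, and define the It\^o correction $\cC$ by
\[
\dd Y\,F\,\dd Y=(S\av F+\cC[F])\,\dd u.
\]
Since $\dd(G^{-1})=Sg\,\dd u-\dd Y$, It\^o's formula gives
\begin{equation}\label{dG}
\dd G=G\,\dd Y\,G+G\,\cC[G]\,G\,\dd u.
\end{equation}
The martingale part of $\dd g$ is $\dd\cN:=\dd\cM+T\dd V=(1-T\cA)^{-1}\dd\cM$, and $\dd V=\cA\,\dd\cN$. Hence
\begin{equation}\label{dzeta}
\dd g=\dd\cN+\av{G\cC[G]G}\dd u,\qquad \dd\zeta=(1-u)S\big(\Pi\,\dd\cN+\av{G\cC[G]G}\dd u\big).
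\end{equation}
Only the smoothed noise $\Pi\,\dd\cN$ enters $\zeta$. This is the purpose of $V$.

A \emph{companion flow} is a solution of $\dd y_u=S\av R\,\dd u-\dd V$, where $R=(y_u-H_u)^{-1}>0$ and $V$ is the same process as above. Then \eqref{dG} holds with $R$ in place of $G$. The flow $z_u$ is itself a companion flow.

We use the matrix Freedman inequality \cite{Tro,BGM}. If $X$ is a continuous $N\times N$ matrix martingale started at $0$, and $v=\|\int\dd X\dd X^*\|+\|\int\dd X^*\dd X\|$, then $\PP(\sup\|X\|\ge x,\ v\le v_0)\le2Ne^{-cx^2/v_0}$. If $v\le N^C$, a union bound over dyadic $v_0$, applied to $X$ and to its entries, gives
\begin{equation}\label{freedman}
\sup\|X\|^2\prec v+N^{-D},\qquad \sup\|X\|_{\HS}^2\prec\Tr\int\dd X\dd X^*+N^{-D}.
\end{equation}

\subsection{Propagators}

Fix $\mu$ as in Theorem \ref{thm:law}; note that $\mu\ge N^{-1/3}$. Put
\[
t_*=1+\mu,\qquad \tau_t=t_*-t,\qquad \Theta_t=(t_*-tS)^{-1}=t_*^{-1}\sum_{j\ge0}(t/t_*)^jS^j.
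\]
Thus $\Theta_t1=1/\tau_t$. Let $\xi_t,\ell_t,q_t,\rho_t$ be the quantities \eqref{scales} at $\tau=\tau_t$.

The kernel $S^j$ is the periodization of the transition function $p_j$ of a lazy walk on $\Z^d$. By \cite[Theorem 5.1]{HSC}, for $j\ge1$ and $|x-x'|\le\sqrt j$,
\begin{equation}\label{gauss}
p_j(x)\le Cj^{-d/2}e^{-c|x|^2/j},\qquad |p_j(x)-p_j(x')|\le C|x-x'|j^{-(d+1)/2}e^{-c|x|^2/j},
\end{equation}
and $p_j(x)\ge cj^{-d/2}e^{-C|x|^2/j}$ for $|x|\le cj$. In particular, for $0\le\gamma\le1$,
\begin{equation}\label{heat}
\nn{S^j}_\gamma\le Ce^{C\gamma^2j},\qquad e^{\gamma|a-b|}S^j_{ab}\le Ce^{C\gamma^2j}(j^{-d/2}+n^{-d}).
\end{equation}

\begin{lemma}\label{lem:prop}
There is $c_0\in(0,1/4)$ such that the following holds for $1/2\le t\le1$, $0\le u\le t$ and $\gamma=c_0\sqrt{\tau_t}$.
\begin{enumerate}
\item $\nn{\Theta_u}_{4\gamma}\le C/\tau_u$. If $u\ge1/2$ and $j\le c_0/\tau_u$, then $\nn{(1-u)\Theta_uS(1-S^j)}_\gamma\le1/4$.
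\item For each $\Lambda\ge1$ there is a kernel $\Xi\ge0$ with
\[
e^{2\gamma|a-b|}(S\Theta_u)_{ab}\le C\Lambda^{1/2}\tau_t^{-1}\ell_t^{-d}+\Xi_{ab},\qquad \nn\Xi\le C\Lambda^{-1/d}/\tau_t.
\]
\item If $Z$ is symmetric and $Z_{ab}=0$ for $|a-b|>r\ge1$, then
\[
\nn{\Theta_tZ\Theta_t}\le C\tau_t^{-1}\big(r^2\nn Z+\|\Theta_tZ1\|_\infty\big).
\]
\item The stochastic kernel $P=\tau_tS\Theta_t$ satisfies, for a fixed integer $C_1$ and $|a-b|\le\xi_t\sqrt{j/2}$,
\[
|P^j_{ak}-P^j_{bk}|\le C\frac{|a-b|}{\xi_t\sqrt j}P^{C_1j}_{ak}+Ce^{-cj}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The first bound follows by summing \eqref{heat}. For the second, use $u\Theta_u(1-S)=1-\tau_u\Theta_u$ and $1-S^j=(1-S)\sum_{i<j}S^i$. These bound the norm by $Cj\tau_u\le Cc_0$.

(2) Let $\Xi$ collect the terms $S^j$ with $1\le j\le\Lambda^{-1/d}/\tau_t$. Apply the pointwise bound in \eqref{heat} to the others.

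(3) Write $\Theta=\Theta_t$. Let $A\ge0$ be a kernel supported on $|k-k'|\le r$. By \eqref{gauss}, $\sum_{k,k'}A_{kk'}|S^j_{ak}-S^j_{ak'}|\le C\nn A\min(1,r/\sqrt j)$. Summing over $j$ gives the first of the bounds
\begin{equation}\label{grad}
\sum_{k,k'}A_{kk'}|\Theta_{ak}-\Theta_{ak'}|\le Cr\xi_t\nn A,\qquad \sum_b|\Theta_{bk}-\Theta_{bk'}|\le C|k-k'|\xi_t,
\end{equation}
and the second is proved in the same way. Let $m=Z1$. The entries of $\Theta(Z-\mathrm{diag}\,m)\Theta$ are
\[
-\tfrac12\sum_{k,k'}Z_{kk'}(\Theta_{ak}-\Theta_{ak'})(\Theta_{bk}-\Theta_{bk'}),
\]
so \eqref{grad} bounds its norm by $Cr^2\xi_t^2\nn Z$. For the diagonal part let $\theta=\Theta m$ and $y=\Theta f$, where $\|f\|_\infty\le1$. A direct computation gives
\[
m_ay_a=[\Theta^{-1}(\theta y)]_a+t\sum_bS_{ab}(\theta_a+\theta_b)(y_b-y_a)+\theta_a(f_a-\tau_ty_a).
\]
Apply $\Theta$. The first and last terms give at most $C\|\theta\|_\infty/\tau_t$. The summand in the middle term is antisymmetric in $a,b$, and $|y_b-y_a|\le C\xi_t$. So \eqref{grad} with $A=S$ gives the same bound for it.

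(4) We have $P^j=\mathbb ES^i$, where $i$ is a sum of $j$ independent geometric variables of mean $t_*/\tau_t$. It lies in $[j\xi_t^2/2,2j\xi_t^2]$ except with probability $Ce^{-cj}$. If $i$ and $i'/C_1$ both lie in this interval and $C_1$ is large, the Gaussian bounds give $|p_i(x)-p_i(x')|\le C|x-x'|i^{-1/2}p_{i'}(x)$. Periodize and average over $i,i'$.
\end{proof}

\section{Resolvent estimates}\label{sec:ind}

\subsection{The induction on scales}

Fix a small $\delta>0$. Choose times $0=t_0<t_1<\dots$, ending at $1$, with a constant ratio $K=\tau_{t_j}/\tau_{t_{j+1}}\in[N^{\delta/2},N^\delta]$. There are $O(1/\delta)$ of them, and $t_1\ge1/2$. Put
\[
\Gamma=N^{\delta^{1/3}},\qquad \Lambda=N^{\delta^{1/4}},\qquad \beta_t=(\Lambda^5\rho_t)^{1/2}.
\]
Constants in the exponents of $K,\Gamma,\Lambda$ will depend neither on $\delta$ nor on the step. We take $\delta$ so small that, for each such constant $C$,
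\begin{equation}\label{hier}
N^{C\sqrt\delta}\le\Gamma,\qquad \Gamma^C\le\Lambda^{1/d},\qquad \Lambda^C\le N^{\fc}.
\end{equation}
For consecutive times $s<t$ we have $q_s\le Cq_t$, $\rho_s\le C\rho_t$, and
\begin{equation}\label{rho}
\rho_s(\ell_t/\ell_s)^{4-d}\le C\rho_t,\qquad\qquad \rho_sK^{2-d/4}\le C\rho_t\quad\text{if }\xi_t\le n.
\end{equation}
Indeed, $M\rho$ is of order $\xi^{\max(0,6-d,4-d/2)}$ when $\xi\le n$, and of order $\xi^6\ell^{-d}$ when $d\le4$. Also $\rho_t\le CN^{-\fc}$ at all times.

We measure the blocks of $G$ as follows. For $\gamma\ge0$ let $w_a(b)=e^{\gamma|a-b|}$ and $\cD_a=I_aGw_a^2GI_a$. Define
\[
\sQ^\gamma=\max_aM^{-1/2}\|\cD_a\|_{\HS},\qquad \sI^\gamma=\max_a\|\cD_a\|,\qquad \sJ_p^\gamma(F)=\max_a\Big(\sum_bw_a(b)^{p/2}\|F_{ab}\|^p\Big)^{1/p},
\]
where $F$ is Hermitian and $p\in\{2,3\}$. Their target sizes at time $t$ are
\[
\bar\sQ_t=\Lambda q_t^{1/2}/\tau_t,\qquad \bar\sI_t=\Lambda^3q_t/\tau_t,\qquad \bar\sJ_{2,t}=\beta_t(M/\tau_t)^{1/2},\qquad \bar\sJ_{3,t}=(Mq_t)^{1/3}.
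\]

\begin{definition}\label{def:adm}
An $\mathcal F_t$-measurable function $z$ on $\T$ is \emph{admissible at time} $t$ if $z>H_t$ w.h.p.\ and the following holds for some deterministic $r$ with $\xi_t\le r\prec\xi_t$.
\begin{enumerate}
\item[(a)] $\|G\|\prec\tau_t^{-2}$, and $G$ has range $r$ w.h.p.
\item[(b)] $Z:=T-\Theta_t$ satisfies $\nn Z\prec\beta_t/\tau_t$, and $\tau_t^3\av{G^3}-t_*^{3/2}\prec\Lambda\beta_t$.
\item[(c)] $\sQ^0\prec\bar\sQ_t$, $\sI^0\prec\bar\sI_t$, and $\sJ_p^0(G)\prec\bar\sJ_{p,t}$ for $p=2,3$.
\item[(d)] $\zeta-\bar\zeta\prec\Lambda\beta_t^2\tau_t^2$ for a number $\bar\zeta=2+o(1)$, which is deterministic if $\xi_t\le n$.
\item[(e)] $z_a$ depends only on the restriction of $(H_u)_{u\le t}$ to $B(a,r)$, and this dependence commutes with translations of $\T$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:ind}
Let $s<t$ be consecutive times. If there is an admissible function at time $s$, then there is one at time $t$.
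\end{theorem}

All the norms in Definition \ref{def:adm} are stable under arbitrary perturbations that are small compared with the gap.

\begin{lemma}\label{lem:pert}
Let $z$ satisfy (a)--(c) at time $t$, and write $\tau=\tau_t$. Let $v$ be any random function with $\|v\|_\infty\prec\theta\tau^2$, where $\theta\le N^{-c}$. Denote the quantities at $z+v$ by primes. Then $z+v$ satisfies (a), and
\[
\nn{T'-T}\prec\theta/\tau,\qquad \av{G'^3-G^3}\prec\theta\tau^{-3}.
\]
For $j\ge1$, the terms and remainders of order $j$ in the resolvent expansions of $g'$ and $T'f$ are $\prec\theta^j\tau$ and $\prec\theta^j\tau^{-1}\|f\|_\infty$, respectively. If $\theta\le\beta_t$, then $z+v$ also satisfies (b) and (c).
\end{lemma}

\begin{proof}
Let $\log w$ be $1/r$-Lipschitz. By (a), $\|w^xGw^{-x}\|\le N^2$ for $\re x=(\log N)^2$. The three lines theorem gives $\|wGw^{-1}\|\prec\tau^{-2}$. By the Neumann series, $G'>0$ obeys the same bound, so it has range $r(\log N)^2$.

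Since $G'-G=-G'vG$, we have $\|(G'-G)\mathbf x\|\prec\theta\|G\mathbf x\|$ uniformly in $\mathbf x$. By Cauchy--Schwarz this gives the bound on $T'-T$. It also gives $G'^2\le2G^2$, which controls $\sQ^0$ and $\sI^0$. The claims on $\av{G'^3}$ and on the expansions follow from $|\av{GFG}|\le\|F\|h$. Finally,
\[
\sum_b\|(G'-G)_{ab}\|^2\prec\theta^2M/\tau,\qquad \|(G'-G)_{ab}\|\prec\theta\tau^2\bar\sI_t.
\]
For $\theta\le\beta_t$ this gives $\sJ_2^0(G'-G)\prec\bar\sJ_{2,t}$ and $\sJ_3^0(G'-G)^3\prec\theta^3\Lambda^3Mq_t\le Mq_t$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:law}]
The constant $z=t_*^{1/2}$ is admissible at time $0$. By Theorem \ref{thm:ind} there is an admissible $z$ at time $1$, where $\tau_1=\mu$ and $\zeta=z$. Put $E_\mu=\bar\zeta$ and apply Lemma \ref{lem:pert} with $v=\bar\zeta-z$.
\end{proof}

\subsection{Strategy for the proof of Theorem \ref{thm:ind}}

From now on, $\tau,\xi,\ell,q,\beta,\bar\sQ,\bar\sI,\bar\sJ_p$ without a time index refer to time $t$. The proof has six steps.

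\smallskip\noindent{\bf Step 1} (Renormalization). We change the given function into a function $z_s$ that satisfies (a)--(c) at time $s$, and in addition
\begin{equation}\label{step1}
\zeta_s-\bar\zeta\prec\Lambda\beta^2\tau^2,\qquad \tau_s^2\|\Theta_tZ_s1\|_\infty\prec\beta,
\end{equation}
with a new number $\bar\zeta$ that is deterministic if $\xi\le n$. We then run the flow from $z_s$.

\smallskip\noindent{\bf Step 2} (Weighted bounds). We prove exponential decay on the scale $\xi$.

\smallskip\noindent{\bf Step 3} ($2$-$G$ loop estimate). We prove $\nn{Z_t}\prec\beta/\tau$.

\smallskip\noindent{\bf Step 4} (Block norms). We prove (c) at time $t$.

\smallskip\noindent{\bf Step 5} (Sharp norm bound and conservation of $\zeta$). We prove the rest of (a), (b) and (d).

\smallskip\noindent{\bf Step 6} (Locality). We change $z_t$ slightly to obtain (e).

\subsection{Step 1: Renormalization}

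Let $z$ be admissible at time $s$. Let $X$ be either $h$ or $\zeta$, and put $a_h=\beta_s/\tau_s$, $a_\zeta=\Lambda\beta_s^2\tau_s^2$ and $j_*=\lceil\xi^2(\log N)^2\rceil$. We claim that there is a number $\bar X$, deterministic if $\xi\le n$, such that
\begin{equation}\label{clt}
S^j(X-\bar X)\prec a_X\min\big(1,(\xi_s^2/j)^{d/4}\big)\qquad\text{for }0\le j\le j_*,
\end{equation}
and that for $\xi>n$ the left side is negligible once $j\ge n^2(\log N)^2$.

Suppose first that $\xi_s\le n$. Then $X$ is within $O_\prec(a_X)$ of a deterministic number. By (a) and the resolvent identity, $X_a$ changes negligibly if $z-H_s$ is replaced by its restriction to $B(a,2r+2)$. After truncation, we obtain by (e) a stationary field with range of dependence $Cr$. Split $\T$ into $Cr^d$ classes, on each of which this field is independent. Hoeffding's inequality and \eqref{heat} show that $S^jX$ is within $O_\prec(a_X\xi_s^{d/2}(j^{-d/4}+n^{-d/2}))$ of the expectation of this field. If $\xi\le n$, let $\bar X$ be that expectation; then \eqref{clt} follows.

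If $\xi>n$, let $\bar X$ be the spatial average of $X$. Then $S^j(X-\bar X)$ is negligible for $j\ge n^2(\log N)^2$, by the spectral gap of $S$. For smaller $j$, \eqref{clt} follows from the preceding bound if $\xi_s\le n$, and from (b) and (d) if $\xi_s>n$. This proves the claim.

Now put $z_s=z+v_0+v$, where
\[
v_0=\tfrac12t_*^{-3/2}\tau_s^3(\bar h-\tau_s^{-1}),\qquad v=-\Theta_s^{-1}\sum_{i<j_*}t_*^{-i-1}S^i(\zeta-\bar\zeta).
\]
The constant $v_0$ is $\prec\beta_s\tau_s^2$. Since $\Theta_s^{-1}=s(t_*-S)+(1-s)t_*$, we have $v\prec Ka_\zeta\le\beta_s\tau_s^2$. So $z_s$ satisfies (a)--(c) by Lemma \ref{lem:pert}. Using that lemma, (b), and the identity $1-(1-s)S\Theta_s=(t_*-S)\Theta_s$, we get
\begin{align*}
\zeta(z_s)&=\bar\zeta+\mu v_0/\tau_s+t_*^{-j_*}S^{j_*}(\zeta-\bar\zeta)+O_\prec(\beta_s^2\tau_s^2),\\
h(z_s)-\tau_s^{-1}&=h-\bar h+O_\prec(K\Lambda\beta_s^2/\tau_s).
\end{align*}
In the first line, the third term is negligible if $\xi>n$. Otherwise it is $\prec\Lambda\beta_s^2K^{2-d/4}\tau^2$ by \eqref{clt}. Together with \eqref{rho} and $K^2\le\Lambda$, this gives the first bound in \eqref{step1}, after renaming $\bar\zeta+\mu v_0/\tau_s$ as $\bar\zeta$. The left side of the second line is $Z_s1$. Summing \eqref{clt} over $j\le\ell^2(\log N)^2$ gives
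\[
\tau_s^2\|\Theta_tZ_s1\|_\infty\prec\beta_s\max\big(1,(\ell/\ell_s)^{2-d/2}\big)+K^2\Lambda\beta_s^2.
\]
By \eqref{rho}, this is the second bound in \eqref{step1}.

\section{Analysis of the flow}\label{sec:flow}

\subsection{Stopping time and It\^o corrections}

Run the flow on $[s,t]$ from $z_s$, with $\Pi=S^{\lfloor c_0/\tau_s\rfloor}$. For $s=0$ this means $\Pi=1$ and $V=0$. Put
\[
\gamma=c_0\sqrt\tau,\qquad \fe=\Lambda^3q/M\le\beta^2/\Lambda^2,\qquad\text{so that}\quad \bar\sI=\fe M/\tau.
\]
Let $\sigma$ be the supremum of the times in $[s,t]$ up to which
\begin{equation}\label{stop}
\begin{gathered}
\max_a\|w_aGw_a^{-1}\|\le\Gamma\tau^{-2},\qquad \nn Z\le\Gamma\beta/\tau,\qquad \nn Z_{2\gamma}\le(\Lambda\tau)^{-1},\\
\sQ^\gamma\le\Gamma\bar\sQ,\qquad \sI^\gamma\le\Gamma\bar\sI,\qquad \sJ_p^\gamma(G)\le\Gamma\bar\sJ_p\quad(p=2,3).
\end{gathered}
\end{equation}
Here $Z=T_u-\Theta_u$. At time $s$ the range is much smaller than $1/\gamma$. Hence the weighted norms obey the same bounds as the unweighted ones in (a)--(c); for the operator norm see the proof of Lemma \ref{lem:pert}. Steps 2--4 improve each bound in \eqref{stop} on $[s,\sigma]$, which shows that $\sigma=t$ w.h.p.

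We write $X\la X'$ if $|X|\le\Gamma^CX'$ w.h.p., uniformly on $[s,\sigma]$. This notation absorbs powers of $K$; in particular $t-s\la\tau$. On $[s,\sigma]$, Lemma \ref{lem:prop} gives
\begin{gather}
\nn T_{2\gamma}\le C/\tau_u,\qquad \nn{T\cA}_\gamma\le1/2,\qquad \nn\cL_\gamma\le C\tau_u,\label{apriori}\\
e^{2\gamma|a-b|}(ST)_{ab}\le\varsigma+\Xi_{ab},\qquad \varsigma=C\Lambda^{1/2}\tau^{-1}\ell^{-d},\qquad \nn\Xi\le C\Lambda^{-1/d}/\tau.\label{split}
\end{gather}
Here $\Xi$ now includes the contribution of $Z$.

\begin{lemma}\label{lem:ito}
The following bounds hold on $[s,\sigma]$. Covariances and quadratic variations are per unit time.
\begin{enumerate}
\item The covariance kernels of $\dd\cN$ and $\dd V$ have $\ell^2$ operator norms $\la\fe M^{-1}\tau^{-2}$ and $\la\fe/M$.
\item If $F\ge0$, then $\pm\cC[F]\le\Gamma^C\fe^{1/2}S\av F$. In particular $\dd Y\,F\,\dd Y\le2S\av F\dd u$.
\item The quadratic variation of $\Tr(AB\,\dd Y)$ is
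\[
\la M^{-1}\sum_{k,k'}S_{kk'}\|I_kA\|_{\HS}^2\big(\|BI_{k'}\|^2+\fe\|BI_{k'}\|_{\HS}^2\big).
\]
\item If $R$ is Hermitian and $\log w$ is $\gamma$-Lipschitz, then
\[
\|w\,\cC[R]\,w^{-1}\|\la\tau M^{-2}\sJ_3^\gamma(G)^2\sJ_3^\gamma(R).
\]
If $\log w$ is $\gamma/2$-Lipschitz, $\sJ_3^\gamma(R)$ can be replaced by $\sJ_3^0(R)$. In particular $\|w\,\cC[G]w^{-1}\|\la\fe\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{ito}, the variance of $\sum_af_a\dd\cM_a$ is
\[
M^{-3}\sum_{b,b'}S_{bb'}\|I_bGfGI_{b'}\|_{\HS}^2\le M^{-2}\sI^0\sum_af_a^2h_a\la\fe M^{-1}\tau^{-2}\|f\|_2^2.
\]
Now use \eqref{apriori}.

(2) Let $\Sigma$ be the covariance of $\dd V$. By the Schur product theorem,
\[
\sum_{a,b}\Sigma_{ab}F_{ab}\le\|\Sigma\|\sum_aF_{aa}\le\|\Sigma\|M\av F\le\Gamma^C\fe\,S\av F,
\]
where we used $S_{aa}\ge c$. This bounds $\dd V\,F\,\dd V$. The mixed terms are bounded by Cauchy--Schwarz.

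(3) The part driven by $\dd H$ is bounded by \eqref{ito}. The part driven by $\dd V$ contributes at most $\|\Sigma\|\sum_k|\Tr I_kABI_k|^2$.

(4) Let $x_{ab}=e^{\gamma|a-b|/2}\|G_{ab}\|$ and $y_{ab}=e^{\gamma|a-b|/2}\|R_{ab}\|$. These are symmetric kernels whose rows have $\ell^3$ norms at most $\sJ_3^\gamma(G)$ and $\sJ_3^\gamma(R)$. By \eqref{ito},
\[
(\dd V\,R\,\dd H)_{ab'}=M^{-2}\sum_{k,b}\cL_{ak}S_{bb'}R_{ab}G_{bk}G_{kb'}\,\dd u.
\]
After multiplication by $e^{\gamma|a-b'|}$, the norm of this block is at most
\[
CM^{-2}\sum_{k,b}e^{\gamma|a-k|/2}|\cL_{ak}|S_{bb'}\,y_{ab}\,x_{bk}\,x_{kb'}\,\dd u.
\]
By H\"older's inequality, the sums of this over $b'$ and over $a$ are both at most $CM^{-2}\nn\cL_\gamma\sJ_3^\gamma(G)^2\sJ_3^\gamma(R)\dd u$. The Schur test gives the claim for this term and for its adjoint.

It remains to bound $\sum\Sigma_{ab}R_{ab}$. We have $\Sigma=\cL\Sigma^{\cM}\cL^\top$, where $\Sigma^{\cM}$ is the covariance of $\dd\cM$, and
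\[
|\Sigma^{\cM}_{kk'}|\le M^{-2}\sum_{b,b'}S_{bb'}\|G_{bk}\|\|G_{kb'}\|(T_{bk'}+T_{b'k'}).
\]
By \eqref{apriori}, the rows of $e^{\gamma|a-b|/2}|\Sigma_{ab}|$ therefore have $\ell^{3/2}$ norm $\la\tau M^{-2}\sJ_3^\gamma(G)^2$. H\"older's inequality and the Schur test finish the proof. For $\gamma/2$-Lipschitz weights, no weight has to be put on $R$.
\end{proof}

\subsection{Step 2: Weighted bounds}

We state the main estimate for companion flows, because Section \ref{sec:loc} needs it too. Let $T^R$ be the $2$-$G$ loop of a companion $R$. Let $w=e^{\gamma'|\cdot-a|}$ with $0\le\gamma'\le\gamma$. Given $\mathcal F_s$-measurable functions $f_s^\pm$, put
\[
\psi^\pm=T^R_sf_s^\pm,\qquad f_u^\pm=f_s^\pm-(u-s)S\psi^\pm.
\]

\begin{lemma}\label{lem:super}
Let $K\le\sB_0\le\sB$, $\Gamma\le\sB$ and $\sB^{C}\fe\le1$ for a large constant $C$. Suppose that
\begin{equation}\label{sup1}
\sB_0^{-1}w^{\pm2}\le f_u^\pm,\ \tau\psi^\pm\le\sB_0w^{\pm2}\quad(s\le u\le t),\qquad \|wR_sw^{-1}\|\le\sB_0\tau^{-2}.
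\end{equation}
Suppose also that, up to a stopping time $\sigma'\le\sigma$,
\begin{equation}\label{sup2}
\|wRw^{-1}\|\le\sB\tau^{-2},\qquad \|w\,\cC[R]w^{-1}\|\le\sB\fe\tau,\qquad \|w^{\pm1}RI_b\|^2\le\sB\fe M\tau^{-1}w(b)^{\pm2}.
\end{equation}
Then w.h.p.\ on $[s,\sigma']$, for each fixed even $p$ and with $C$ independent of $p$,
\[
|T^R_uf_u^\pm-\psi^\pm|\le\sB^C\fe^{1/2}\psi^\pm,\qquad \|wRw^{-1}\|\le N^{1/p}\sB_0^{Cp}\tau^{-2}.
\]
\end{lemma}

\begin{proof}
Write $T=T^R$, and put $\mathfrak a_u=(t-u+\tau/(2\sB_0^2))^{-1}$. By \eqref{sup1},
\begin{equation}\label{au}
S\psi^\pm\le\mathfrak a_uf_u^\pm,\qquad \int_s^t\mathfrak a_u\,\dd u\le4\log\sB_0.
\end{equation}
We stop in addition when $Tf^\pm\le2\psi^\pm$ fails; the first conclusion will show that this does not happen. Omit the sign. Applying It\^o's formula to $Tf=\av{RfR}$ gives
\[
\dd(Tf-\psi)=TS(Tf-\psi)\,\dd u+\dd\cE,
\]
\[
\dd\cE_b=\av{R\,\cC[RfR]R}_b\,\dd u+2\re\av{RfR\,\cC[R]R}_b\,\dd u+2M^{-1}\re\Tr(RI_bRfR\,\dd Y).
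\]
By Lemma \ref{lem:ito}(2) and \eqref{sup2}, the two drift terms are at most $\sB^C\fe^{1/2}\psi_b/\tau$. For the martingale use Lemma \ref{lem:ito}(3) with $A=RI_b$ and $B=I_bRfR$. We have $\|I_kA\|_{\HS}^2=MT_{bk}$ and
\[
\|BI_k\|^2+\fe\|BI_k\|_{\HS}^2\le\sB^C\fe^2M^2\tau^{-2}f_bf_k.
\]
So its quadratic variation is at most $\sB^C\fe^2\psi_b^2/\tau$. Thus $|\cE|\le\sB^C\fe^{1/2}\psi$ w.h.p. Since $TS\psi\le2\mathfrak a_u\psi$, Gronwall's inequality in the norm $\|\cdot/\psi\|_\infty$ gives the first conclusion.

For the second, let $\widetilde R=(f^+)^{1/2}R(f^-)^{1/2}$, and let $\mathcal X$ be its Hermitian dilation. We apply It\^o's formula to $\log\|\mathcal X\|_p$. By \eqref{au} and \eqref{sup2}, the drift of $\widetilde R$ contributes at most $\mathfrak a_u+\sB^C\fe/\tau$. By Lemma \ref{lem:ito}(2) and \eqref{au},
\[
\dd\widetilde R\,\dd\widetilde R^*\le2(f^+)^{1/2}R\,(STf^-)\,R(f^+)^{1/2}\dd u\le4\mathfrak a_u\widetilde R\widetilde R^*\dd u.
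\]
The same holds in the other order, so $(\dd\mathcal X)^2\le4\mathfrak a_u\mathcal X^2\dd u$. For Hermitian $A$ we have $|\Tr\mathcal X^jA\mathcal X^{p-2-j}A|\le\Tr\mathcal X^{p-2}A^2$. Hence the second order terms contribute at most $2p\,\mathfrak a_u$.

The martingale part is a convex combination of the terms $\re\,\mathbf v^*(f^-)^{-1/2}\dd Y\,R(f^-)^{1/2}\mathbf v$, where $\mathbf v$ runs over the right singular vectors of $\widetilde R$. By Lemma \ref{lem:ito}(2), each has quadratic variation at most
\begin{equation}\label{logmart}
2M^{-1}\sum_{k,k'}S_{kk'}(f_k^-)^{-1}\|I_k\mathbf v\|^2\|I_{k'}R(f^-)^{1/2}\|^2\le\sB^C\fe/\tau.
\end{equation}
So the martingale is $o(1)$ w.h.p., and $\|\widetilde R_u\|_p\le\sB_0^{Cp}\|\widetilde R_s\|_p$. The second conclusion follows from \eqref{sup1}.
\end{proof}

Apply the lemma with $R=G$, $w=w_a$ and $f_s^\pm=\Theta_s^{-1}\Theta_tw^{\pm2}$. Then
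\[
\psi^\pm=\Theta_tw^{\pm2}+O(K^C\beta w^{\pm2}/\tau),\qquad f_u^\pm=\Theta_u^{-1}\Theta_tw^{\pm2}+O(K^C\beta w^{\pm2}).
\]
Here $\Theta_u^{-1}\Theta_t=1+(t-u)S\Theta_t$. Moreover, $\tau\Theta_tw^{\pm2}$ is comparable to $w^{\pm2}$, by Lemma \ref{lem:prop}(1) and Cauchy--Schwarz. So \eqref{sup1} holds with $\sB_0=K^C$, and \eqref{sup2} holds with $\sB=\Gamma^C$. Taking $p$ of order $\delta^{-1/2}$, we get
\begin{equation}\label{wG}
\max_a\|w_aGw_a^{-1}\|\le N^{C\sqrt\delta}\tau^{-2}.
\end{equation}
We also get $(Zf_u^+)_a\la\beta/\tau$. The negative part of $Z_{ab}$ is at most $(\Theta_u)_{ab}$, so
\[
\sum_b(Z_{ab})_-w_a(b)^2\le\nn Z^{1/2}\nn{\Theta_u}_{4\gamma}^{1/2}\la\beta^{1/2}/\tau.
\]
Hence $\nn Z_{2\gamma}\la\beta^{1/2}/\tau$. This improves the first and third bounds in \eqref{stop}.

\subsection{Step 3: The $2$-$G$ loop estimate}

Write $T_u=T_s+\int_s^uTST+\cE_u$, where
\[
\dd\cE_{ab}=\av{G\,\cC[GI_bG]G}_a\dd u+2\re\av{GI_bG\,\cC[G]G}_a\dd u+2M^{-1}\re\Tr(GI_aGI_bG\,\dd Y).
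\]
By Lemma \ref{lem:ito}(2), (4) and Cauchy--Schwarz, the drift terms have row sums $\la\fe^{1/2}\tau^{-2}$. For the martingale, use Lemma \ref{lem:ito}(3) with $A=GI_aGI_b$ and $B=I_bG$. Its quadratic variation is $\la T_{ab}\pi_b$, where
\[
\pi_b=M^{-2}\sum_{k,k'}S_{kk'}\|G_{ka}\|^2\big(\|G_{bk'}\|^2+\fe MT_{bk'}\big),\qquad \sum_b\pi_b\la\beta^4\tau^{-2}.
\]
Next, \eqref{dG} and the second bound in \eqref{freedman} give
\[
\sum_b\sup_uT_{ab}\prec h_a(s)+\int(TSh)_a\,\dd u+\tau_s\int M^{-1}\|G\,\cC[G]GI_a\|_{\HS}^2\,\dd u\la1/\tau.
\]
By \eqref{freedman} and Cauchy--Schwarz, the row sums of the martingale are therefore
\[
\la\Big(\sum_b\sup_uT_{ab}\Big)^{1/2}\Big(\int\sum_b\pi_b\,\dd u\Big)^{1/2}\la\beta^2/\tau.
\]
Thus $\nn\cE\la\beta/(\Lambda\tau)$.

Since $\partial_u\Theta_u=\Theta_uS\Theta_u$, the kernel $Z-\cE$ has derivative $\Theta_uSZ+ZS\Theta_u+ZSZ$. With $\cU_u=\Theta_u\Theta_s^{-1}$, which has norm at most $K$, Duhamel's formula gives
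\[
\nn{Z_u-\cU_uZ_s\cU_u}\la\beta/(\Lambda\tau).
\]
This improves the second bound in \eqref{stop}. Moreover $\cU_t=s/t+(t-s)(t_*/t)\Theta_t$. Up to negligible errors, $Z_s$ is supported within distance $\prec\xi_s$ of the diagonal. So Lemma \ref{lem:prop}(3) and \eqref{step1} give
\[
\nn{\cU_tZ_s\cU_t}\prec K\nn{Z_s}+\tau_s^2\tau^{-1}\big(\xi_s^2\nn{Z_s}+\|\Theta_tZ_s1\|_\infty\big)\prec\beta/\tau.
\]
Once we know that $\sigma=t$, this proves $\nn{Z_t}\prec\beta/\tau$.

\subsection{Step 4: Block norms}

Let $U=w_aGI_a$, so that $\cD_a=U^*U$. By Lemma \ref{lem:ito}(2), (4) and \eqref{apriori},
\begin{equation}\label{dD}
\dd\cD_a\le\frac{C}{\tau_u}\cD_a\,\dd u+\dd X+\dd X^*,\qquad \dd X=A\,\dd Y\,GI_a,\quad A=I_aGw_a^2G.
\end{equation}
Put $\widehat A=Aw_a^{-1}=U^*(w_aGw_a^{-1})$. By \eqref{stop} and $w_a\le w_a(k)w_k$,
\[
\|\widehat A\|_{\HS}^2\la M\tau^{-5},\qquad \|\widehat A\|^2\la\tau^{-4}\bar\sI,\qquad \|\widehat AI_k\|\la\bar\sI,\qquad \|\widehat AI_k\|_{\HS}^2\le\|\cD_a\|_{\HS}\|\cD_k\|_{\HS}\la M\bar\sQ^2.
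\]
By Lemma \ref{lem:ito}(2) and \eqref{split},
\[
\dd X\dd X^*\le2\Big(\varsigma\widehat A\widehat A^*+\sum_k\Xi_{ka}\widehat AI_k\widehat A^*\Big)\dd u,\qquad \dd X^*\dd X\le2I_aG\,(S\av{A^*A})\,GI_a\,\dd u\le\Gamma^C\bar\sQ^2\cD_a\,\dd u.
\]
Integrating and using $\tau^{-3}\ell^{-d}\le q$, we get
\begin{align*}
M^{-1}\Tr\textstyle\int\dd X\dd X^*&\la\Lambda^{1/2}q\tau^{-2}+\Lambda^{-1/d}\bar\sQ^2\le2\Lambda^{-1/d}\bar\sQ^2,\\
\big\|\textstyle\int\dd X\dd X^*\big\|+\big\|\int\dd X^*\dd X\big\|&\la\Lambda^{1/2}q\tau^{-1}\bar\sI+\Lambda^{-1/d}\bar\sI^2+\tau\bar\sQ^2\bar\sI\le3\Lambda^{-1/d}\bar\sI^2.
\end{align*}
Both norms of $\cD_a$ are monotone on positive matrices. So \eqref{freedman}, \eqref{hier} and Gronwall's inequality give $\sQ^\gamma\le K^C\bar\sQ$ and $\sI^\gamma\le K^C\bar\sI$.

The same argument applies with $w_a$ replaced by $1$. In that case the rate $C/\tau_u$ in \eqref{dD} becomes $(1+\Gamma^C\beta)/\tau_u$, because $h=1/\tau_u+Z1$. The Gronwall factor is then at most $2K$. Since $K\bar\sQ_s\le C\bar\sQ$ and $K\bar\sI_s\le C\bar\sI$, we obtain $\sQ^0\prec\bar\sQ$ and $\sI^0\prec\bar\sI$.

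For $\sJ_p$, write $G_u=G_s+X+F$, where now $X=\int G\,\dd Y\,G$ and $F=\int G\,\cC[G]G\,\dd u$. By Lemma \ref{lem:ito}(4),
\[
\|w_aFI_a\|_{\HS}^2\la\fe^2M/\tau,\qquad \|F_{ab}\|\la\fe\tau^2\bar\sI.
\]
Hence $\sJ_2^\gamma(F)^2\la\fe^2M/\tau$ and $\sJ_3^\gamma(F)^3\la\fe^3\Lambda^3Mq$. So $\sJ_p^\gamma(F)\le\bar\sJ_p$.

Next, $\dd X_{ab}\dd X_{ab}^*\le2\sum_k(ST)_{kb}G_{ak}G_{ka}\dd u$, and symmetrically for $\dd X_{ab}^*\dd X_{ab}$. With $x_{ab}=e^{\gamma|a-b|/2}\|G_{ab}\|$, \eqref{split} and \eqref{freedman} give
\[
e^{\gamma|a-b|}\sup_u\|X_{ab}\|^2\prec\int\Big(\varsigma\,\sI^\gamma e^{-\gamma|a-b|}+\sum_k\Xi_{kb}x_{ak}^2+\sum_k\Xi_{ka}x_{kb}^2\Big)\dd u+N^{-D}.
\]
Taking the $\ell^{p/2}$ norm in $b$ yields
\[
\sJ_p^\gamma(X)^2\la\Lambda^{1/2}\ell^{2d/p-d}\,\bar\sI+\Lambda^{-1/d}\bar\sJ_p^2.
\]
The first term is $\Lambda^{7/2}q/\tau$ for $p=2$, and at most $\Lambda^{7/2}q^{4/3}$ for $p=3$. In both cases it is at most $\bar\sJ_p^2/\Lambda$. Thus $\sJ_p^\gamma(G)\prec\bar\sJ_p$.

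All bounds in \eqref{stop} have now been improved. So $\sigma=t$ w.h.p., and (c) holds at time $t$. By \eqref{wG}, $G_t$ has range $\prec\xi$.

\subsection{Step 5: Sharp norm bound and conservation of $\zeta$}

The second order It\^o terms of $\av{G^3}$ are
\[
2\re\av{G(Sh+\cC[G^2])G^2}+\av{G(S\av{G^3}+\cC[G^3])G}=\big(2/\tau_u+\Theta_uS\big)\av{G^3}+O(\Gamma^C\beta\tau^{-4}).
\]
Here we used $|\av{GFG}|\le\|F\|h$. In the same way, the drift in \eqref{dG} contributes $\la\fe\tau^{-4}$. The martingale part consists of the terms $M^{-1}\Tr(G^iI_aG^{4-i}\dd Y)$, $i=1,2$, and their conjugates. We have $\|G^iI_a\|_{\HS}^2\la M\tau^{3-4i}$, and
\[
\|(G^j)_{ak}\|^2+\fe\|(G^j)_{ak}\|_{\HS}^2\la\fe^2M^2\tau^{6-4j}\qquad(j=2,3).
\]
By Lemma \ref{lem:ito}(3), the quadratic variation is $\la\fe^2\tau^{-7}$. Thus $y=\tau_u^3\av{G^3}-t_*^{3/2}$ solves $\dd y=(\Theta_uS-1/\tau_u)y\,\dd u+\dd\cE$ with $\cE\la\beta$. The kernel $\Theta_uS-1/\tau_u$ is a Markov generator of norm at most $2/\tau$. Hence $\|y_t\|_\infty\le\|y_s\|_\infty+\Gamma^C\beta\prec\Lambda\beta$. This completes (b). The same bound gives $\av{G^3}\le2\tau_u^{-3}$ on $[s,t]$.

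Now let $p=2\lceil\log N\rceil$. By Lemma \ref{lem:ito}(2), the second order term of $\Tr G^p$ is at most
\[
(1+o(1))\frac p2\sum_{i=2}^pM\sum_{a,b}S_{ab}\av{G^i}_a\av{G^{p+2-i}}_b.
\]
For $i=2$ and $i=p$, the summand is at most $\|h\|_\infty\Tr G^p$. For the other $i$, use the spectral decomposition of $G$ and $x^iy^{p+2-i}\le x^3y^{p-1}+x^{p-1}y^3$. This bounds the summand by $4\tau_u^{-3}\Tr G^{p-1}$. So the drift of $\log\|G\|_p$ is at most $\frac32\tau_u^{-1}+Cp\tau_u^{-3}/\|G\|_p$. Its martingale part is $o(1)$, as in \eqref{logmart}. Therefore
\[
\|G_t\|_p\le2K^{3/2}\|G_s\|_p+Cp\int_s^t(\tau_u/\tau)^{3/2}\tau_u^{-3}\,\dd u\prec\tau^{-2}.
\]
This completes (a).

By \eqref{heat}, the rows of $\Pi$ have squared $\ell^2$ norm $\la\ell^{-d}$. By Lemma \ref{lem:ito}(1), the total quadratic variation of $(\Pi\cN)_a$ is $\la\ell^{-d}\fe M^{-1}\tau^{-1}\le\fe^2\tau^2$. Also $\av{G\,\cC[G]G}\la\fe$. Hence \eqref{dzeta} gives
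\begin{equation}\label{cons}
\Pi(g_t-g_s)\la\fe\tau,\qquad \zeta_t-\zeta_s\la\fe\tau^2.
\end{equation}
With \eqref{step1}, this proves (d).

\subsection{Step 6: Locality}

All constructions so far commute with translations; we set $z_t=0$ if $\sigma<t$. If $\xi>n$, then (e) holds with $r=d\xi$. So let $\xi\le n$. Then the constants chosen in Step 1 are deterministic.

Fix $a$ and a radius $r_*\prec\xi$ that exceeds $\xi$ and all previous ranges by a factor $(\log N)^4$. Resample the Brownian motions of all entries that are not within $B(a,r_*)$, and mark the resulting objects with a tilde. By (a) and (e) at time $s$, the functions $\zeta_s$ and $g_s$ produced in Step 1 change negligibly on $B(a,3r_*/4)$. By \eqref{cons},
\[
z_t=\zeta_s-(1-t)S\Pi g_s-\cA g_t+O(\Gamma^C\fe\tau^2).
\]
So $x=z_t-\tilde z_t$ satisfies $x=-\cA(g_t-\tilde g_t)+O(\Gamma^C\fe\tau^2)$ on $B(a,r_*/2)$. Apply \eqref{convex} in both directions and use \eqref{wG}. Up to negligible errors, this gives
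\[
-\widetilde Tx\le g_t-\tilde g_t\le-Tx\qquad\text{on }B(a,3r_*/4).
\]
All these functions are polynomially bounded. Hence, on all of $\T$,
\[
|x|\le A|x|+\Gamma^C\fe\tau^2+N^C\mathbf 1_{B(a,r_*/2)^c},\qquad A=|\cA\Theta_t|+|\cA|(|Z|+|\widetilde Z|).
\]
By Lemma \ref{lem:prop}(1) and \eqref{stop}, $\nn A_\gamma\le1/2$. Iteration gives $x_a\la\fe\tau^2$.

Let $z'_a$ be the smallest conditional median of $z_t(a)$ given the noise in $B(a,r_*)$. Given this noise, $z_t(a)$ and $\tilde z_t(a)$ are independent with the same law. So $\PP(|z_t(a)-z'_a|>\theta)\le2\PP(|x_a|>\theta)$ for all $\theta$, and $z'-z_t\la\fe\tau^2$. The function $z'$ satisfies (e). By Lemma \ref{lem:pert} it also satisfies (a)--(d). This proves Theorem \ref{thm:ind}. \qed

\section{Localization of the top eigenvector}\label{sec:loc}

We prove Theorem \ref{thm:loc}(i). Let $\mu$ be as in \eqref{muc}, with $\e_1$ small in terms of $d,\alpha,\e$, and then take $\delta$ small in terms of $\e_1$. Consider the last step $[s,1]$ of the induction. Thus $\tau=\mu$ and $\tau_s=K\mu$. Put
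\[
\kappa=\tau_s^2,\qquad \eta=K^{-1/10},\qquad \omega=\xi_c^{-4}N^{-\e_1},\qquad \omega'=\kappa(\omega/\kappa)^7.
\]
Then $K^2\le\kappa/\omega\le N^{4\e_1}$. For $d\in\{5,6,7\}$ we have $q\le2\max(1,\xi_c^{6-d})\le2M^{2/3}$, so
\begin{equation}\label{small}
\fe\le M^{-1/4}.
\end{equation}
It is essential that this bound does not depend on $\e_1$. This is where $d>4$ is used.

\subsection{The self-consistent equation at time $s$}

In this subsection $H_s$ is fixed, and all arguments are deterministic. We work on the high probability event where the $\prec$ estimates at time $s$ hold with factors smaller than any power of $1/\eta$ that we need. Let $z=z_s$ and $\bar\zeta$ be as in Step 1, so that $|\zeta(z)-\bar\zeta|\le\kappa/K$. Let $G=G_s(z)$, $P=\tau_sS\Theta_s$, and
\[
\cY=\{y:\ \|y-z\|_\infty\le\eta\kappa\}.
\]
By Lemma \ref{lem:pert}, the resolvents $G_s(y)$ with $y\in\cY$ have a common range $r\prec\xi_s$. For $y=z-\kappa\phi\in\cY$, the same lemma gives
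\begin{equation}\label{expand}
\zeta(y)=\bar\zeta+\kappa\big[(P-1)\phi+\tau_s^3S\av{G\phi G\phi G}+o(\eta^2)\big].
\end{equation}
Suppose that $f,f'$ are polynomially bounded, and that on $B(a,r)$ they are $O(1)$ and oscillate by at most $\eta^{1/8}$. Then for $R=G_s(y)$,
\begin{equation}\label{freeze}
\tau_s^3\av{RfRf'R}_a=f_af'_a+o(1).
\end{equation}
Indeed, only the values on $B(a,r)$ matter, $\|R\|\av{R^2}\prec\tau_s^{-3}$, and $\tau_s^3\av{R^3}=1+o(1)$.

In analogy with Lehner's formula \cite{Leh} for the edge of a free model, define
\[
E_-=\min_{y\in\cY}\max_a\zeta(y)_a\le\bar\zeta+\kappa/K,\qquad E_+=\bar\zeta+\eta^2\kappa/2.
\]
Let $E\in[E_-,E_+]$. The map $y\mapsto E-(1-s)Sg(y)$ is increasing, and $\zeta(z+\eta\kappa)>E_+$ by \eqref{expand}. So its iterates, started at $z+\eta\kappa$, decrease. They stay above every $y\in\cY$ with $\zeta(y)\le E$. Hence they converge to a solution $y(E)\in\cY$ of $\zeta(y)=E$, which increases with $E$.

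Put $P_E=(1-s)ST(y(E))$. For $E_-\le E'<E$ let $v=y(E)-y(E')$. Then $E-E'\le v\le\kappa$. All terms in the expansion of $G_s(y(E'))$ around $R=G_s(y(E))$ are positive. Therefore
\begin{equation}\label{vsuper}
(1-P_E)v\ge E-E'+(1-s)S\av{RvRvR}.
\end{equation}
In particular, for $E>E_-$ the spectral radius of $P_E$ is less than one, and
\begin{equation}\label{rowsum}
(1-P_E)^{-1}1\le\kappa/(E-E_-).
\end{equation}

\begin{lemma}\label{lem:liouville}
For large $N$ and all $E\in(E_-,E_+]$, we have $y(E)\ge z-\eta\kappa/2$.
\end{lemma}

\begin{proof}
Write $y(E)=z-\kappa\phi$ and $E=\bar\zeta+\kappa\eta^2\mathsf e$. Suppose that, along a sequence of values of $N$, $\phi(a_0)\ge\eta/2$ for some $a_0$. Averaging \eqref{expand} over $\T$ shows that $-o(1)\le\mathsf e\le1/2$. Hence $(1-P)\phi\prec\eta^2$. By Lemma \ref{lem:prop}(4), for $j\ge\eta^{-1/2}$,
\begin{equation}\label{equi}
|\phi_a-\phi_b|\le2j\|(1-P)\phi\|_\infty+C\eta|a-b|/(\xi_s\sqrt j)+N^{-D}.
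\end{equation}
With $j\approx\eta^{-2/3}$, this shows that \eqref{freeze} applies to $\phi/\eta$. Thus
\[
(1-P)\phi=\phi^2-\eta^2\mathsf e+o(\eta^2).
\]
Center at $a_0$ and measure lengths in units of $\xi_s/\sqrt\eta$, which is $o(n)$. By \eqref{equi} with $j$ a small multiple of $1/\eta$, the functions $\phi/\eta$ are asymptotically equicontinuous. Along a subsequence they converge locally uniformly to some $\Phi:\R^d\to[-1,1]$ with $\Phi(0)\ge1/2$, and $\mathsf e$ converges to some $\mathsf e_\infty\ge0$.

Let $\chi\in C_c^\infty(\R^d)$, viewed as a function on $\T$, and let $D_0=\lambda^2/(1+2d\lambda^2)$. Both $(P-1)\chi$ and $(\tau_s\Theta_s-1)\chi$ equal $\eta(D_0\Delta\chi+o(1))$. Here and below the errors are negligible outside a fixed compact set. Hence
\begin{equation}\label{LE}
-D_0\Delta\Phi=\Phi^2-\mathsf e_\infty\le\Phi^2,
\end{equation}
and $\Phi\in C^2$ by elliptic regularity.

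Next let $T'=T(y(E))$. By Lemma \ref{lem:pert} and \eqref{freeze},
\[
\tau_sT'\chi=\chi+\eta\big(D_0\Delta\chi+2\Phi\chi+o(1)\big).
\]
The kernel $T'$ is positive semidefinite, and $P_E$ has spectral radius less than one. So $(1-s)(T'\chi,ST'\chi)\le(\chi,T'\chi)$ in $\ell^2(\T)$. Insert the expansion, and use $(1-s)/\tau_s=1-o(\eta)$ and $S\chi=\chi+o(\eta)$. In the limit we get the stability inequality
\begin{equation}\label{stable}
2\int\Phi\chi^2\le D_0\int|\nabla\chi|^2.
\end{equation}

We finish with the argument of \cite{Far}. Let $\Psi=\Phi_+^{3/2}$. Test \eqref{LE} with $\Phi_+^2\chi^2$, and apply \eqref{stable} to $\Psi\chi$. After integration by parts this gives
\[
\tfrac89D_0\int|\nabla\Psi|^2\chi^2\le\int\Phi_+^4\chi^2+\mathcal R,\qquad 2\int\Phi_+^4\chi^2\le D_0\int|\nabla\Psi|^2\chi^2+\mathcal R,
\]
where $\mathcal R=C\int\Phi_+^3(|\nabla\chi|^2+|\Delta\chi^2|)$. Thus $\int\Phi_+^4\chi^2\le C\mathcal R$. Take $\chi=\chi_0(\cdot/\mathsf r)^4$, where $\chi_0$ is a cutoff function equal to one near the origin. H\"older's inequality gives $\int\Phi_+^4\chi^2\le C\mathsf r^{d-8}$. Since $d<8$, letting $\mathsf r\to\infty$ shows that $\Phi\le0$. This is a contradiction.
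\end{proof}

\begin{lemma}\label{lem:decay}
There is a deterministic $\gamma'\le\gamma/2$ with $1/\gamma'\prec\omega^{-1/4}$ such that the following holds.
\begin{enumerate}
\item If $E\in[E_-+\omega,E_+]$ and $w=e^{\gamma'|\cdot-a|}$, then $(1-P_E)^{-1}w^{\pm2}\le C(\kappa/\omega)w^{\pm2}$.
\item If $E\in(E_-,E_-+2\omega']$, then $\|(1-P_E)^{-1}1\|_\infty\ge(\kappa/\omega)^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $v=y(E)-y(E-\omega)$. We first show that $v$ varies slowly. It solves $v=\omega+\widetilde Pv$, where $\widetilde P\ge0$ is the average of $(1-s)ST(y)$ over the segment between the two solutions. By Lemma \ref{lem:pert}, $\nn{\widetilde P-P}\prec\eta$.

For $\theta\in[1-\eta^{1/2},1]$ put $v^\theta=(1-\theta\widetilde P)^{-1}1$. Then $\frac12\eta^{-1/2}\le v^\theta\le v^1=v/\omega\le N$. Let $\vartheta(\theta)$ be the maximum of $v^\theta_a/v^\theta_b$ over $|a-b|\le r+1$. At the left endpoint $\vartheta=1+o(1)$. Whenever $\vartheta\le2$, we have $Pv^\theta=(1+O(\eta^{1/2}))v^\theta$ pointwise. Lemma \ref{lem:prop}(4) with $j\approx\eta^{-1/3}$ then gives $\vartheta\le1+\eta^{1/7}$. By continuity in $\theta$, this bound holds at $\theta=1$.

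So \eqref{freeze} applies to $v/v_a$. With $\nu=(\omega/\kappa)^{1/2}$, \eqref{vsuper} yields
\[
(1-P_E)v\ge\omega+v^2/(2\kappa)\ge\nu v.
\]
We convert this gap into decay. Let $T'=T(y(E))$ and $\mathsf d=(T'v/v)^{1/2}=(1+o(1))\tau_s^{-1/2}$. Then $\mathsf dP_E\mathsf d^{-1}=(1-\nu)A_1A_2$, where
\[
A_1=\frac{1-s}{1-\nu}\,\mathsf dS\mathsf d,\qquad A_2=\mathsf d^{-1}T'\mathsf d^{-1}.
\]
These kernels are symmetric and nonnegative, and $A_i(\mathsf dv)\le\mathsf dv$. The diagonal of $A_1$ is bounded below, and $A_2$ is positive semidefinite. So both spectra lie in $[-1+c,1]$.

Let $\log w$ be $x/r$-Lipschitz, with $N^{-1}\le x\le1$. Then $wA_iw^{-1}=A_i+A'+O(x^2)$ in operator norm, where $A'$ is real antisymmetric and $\|A'\|\le Cx$. For a real unit vector $f$ we have $(f,A'f)=0$, so
\[
\|(A_i+A')f\|^2\le1-c\|(1-A_i)f\|^2+Cx\|(1-A_i)f\|+Cx^2\le1+Cx^2.
\]
Taking $x=c\sqrt\nu$ gives $\|w\mathsf dP_E\mathsf d^{-1}w^{-1}\|\le1-\nu/2$. Hence
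\[
[(1-P_E)^{-1}]_{ab}\le C\nu^{-1}e^{-x|a-b|/r}.
\]
Put $\gamma'=x/(r(\log N)^2)$. Then $\omega^{-1/4}\le1/\gamma'\prec\omega^{-1/4}$, so $\gamma'\le\gamma/2$. The distances beyond $1/\gamma'$ contribute negligibly to the claimed bound. For the others use \eqref{rowsum}.

(2) Let $f=(1-P_E)^{-1}1$, and suppose that $\|f\|_\infty<(\kappa/\omega)^3$. Then $y'=y(E)-4\omega'f$ lies in $\cY$ by Lemma \ref{lem:liouville}. By Lemma \ref{lem:pert},
\[
\zeta(y')=E-4\omega'+O_\prec(\omega'^2\|f\|_\infty^2/\kappa)\le E-3\omega'<E_-.
\]
This contradicts the definition of $E_-$.
\end{proof}

\subsection{Transfer to time $1$}

\begin{lemma}\label{lem:CT}
With high probability, $R=(\lambda_1+3\omega-H)^{-1}$ satisfies $\|R_{ab}\|\le Ne^{-\gamma'|a-b|}$ for all $a,b$.
\end{lemma}

\begin{proof}
Let $E\in N^{-10}\Z$ lie in $[E_-+\omega',E_+]$. Let $w=1$, or let $w=e^{\gamma'|\cdot-a|}$ if $E\ge E_-+\omega$. There are polynomially many choices. Start a companion flow at $y_s=y(E)$, and put $f_s^\pm=(1-P_E)^{-1}w^{\pm2}$. Then $f_1^\pm=w^{\pm2}$. By \eqref{rowsum} and Lemma \ref{lem:decay}(1), the bounds \eqref{sup1} hold with $\sB_0=C\kappa/\omega'\le CN^{28\e_1}$.

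Put $\sB_1=N^{\e_1^{1/3}}$. Stop when $\|y_u-z_u\|_\infty$ reaches $\kappa$ or $\|wRw^{-1}\|$ reaches $\sB_1\mu^{-2}$. Until then, $F=R-G=R(z-y)G$ satisfies $\|w^{\pm1}FI_b\|\le\sB_1^2\|w^{\pm1}GI_b\|$, and also the same bound without weights. By \eqref{stop},
\[
\|FI_b\|_{\HS}^2\le\sB_1^CM/\mu,\qquad \|F_{bk}\|^2+\fe\|F_{bk}\|_{\HS}^2\le\sB_1^C\fe^2M^2\mu^2.
\]
Hence $\sJ_3^0(R)^3\le\sB_1^C\fe M^2$. By Lemma \ref{lem:ito}(4), the bounds \eqref{sup2} hold with $\sB=\sB_1^C$. By \eqref{small}, Lemma \ref{lem:super} applies when $\e_1$ is small. With $p$ of order $\e_1^{-1/2}$, it gives
\begin{equation}\label{wR}
\|wRw^{-1}\|\le N^{C\sqrt{\e_1}}\mu^{-2}.
\end{equation}

The martingale part of $\dd\av F_b$ is $M^{-1}\Tr((RI_bF+FI_bG)\dd Y)$. Apply Lemma \ref{lem:ito}(3) to the first term and to the adjoint of the second. The quadratic variation is at most $\sB_1^C\fe^2\mu$. The drift is at most $\sB_1^C\fe$. Since $\partial_u(y-z)=S\av F$, we obtain
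\[
y_u-z_u=y_s-z_s+(u-s)S\big(g_s(y_s)-g_s(z_s)\big)+O(\sB_1^C\fe\mu^2)\prec\eta\kappa.
\]
With \eqref{wR}, this shows that the flow is not stopped. At $u=1$ we have $z_1=\zeta_1$. So \eqref{cons} and $\zeta_s(y_s)=E$ give
\begin{equation}\label{y1}
y_1=E+O(\sB_1^C\fe\mu^2).
\end{equation}
By \eqref{small}, the error is much smaller than both $\omega'$ and $\mu^2/\sB_1$.

First take $E\in[E_-+\omega',E_-+2\omega']$ and $w=1$. Lemma \ref{lem:super} gives $\av{R_1^2}\ge\psi^+/2$, and $(1-s)S\psi^+=f_s^+-1$. By Lemma \ref{lem:decay}(2), $\|\av{R_1^2}\|_\infty\ge c(\kappa/\omega)^3/\tau_s$. On the other hand,
\[
\av{R_1^2}\le(1+\kappa\|R_1\|)^2\av{G_1^2}\le2K(1+\kappa\|R_1\|)^2/\tau_s.
\]
Since $K\le(\kappa/\omega)^{1/2}$, it follows that $\|R_1\|\ge1/\omega$. With \eqref{y1}, this gives $\lambda_1\ge E_--\omega$.

Also $H<z_1\le\bar\zeta+2\kappa/K$. Thus $\lambda_1+3\omega$ is within $N^{-10}$ of a grid point $E\in[E_-+\omega,E_+]$. Apply \eqref{wR} and \eqref{y1} to this $E$, with $w=e^{\gamma'|\cdot-a|}$ for every $a$. A Neumann series replaces $y_1$ by the constant $\lambda_1+3\omega$, and the lemma follows.
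\end{proof}

\subsection{Proof of Theorem \ref{thm:loc}(i)}

Let $r_1=3(\log N)^4/\gamma'\prec\xi_cN^{\e_1/4}$. We may assume that $r_1\le n$, since otherwise the claim is empty. Partition $\T$ into boxes $Q_i$ with sides between $r_1/2$ and $2r_1$. Let $\mathcal B_i$ be the $r_1$-neighborhood of $Q_i$, and let $X_i\le\lambda_1$ be the top eigenvalue of the restriction of $H$ to $\mathcal B_i$.

We first show that, w.h.p., $\mathbf u_1$ is negligible on every $Q_i$ with $X_i\le\lambda_1-3\omega$. Let $R$ be as in Lemma \ref{lem:CT}, and let $R_i$ be the resolvent of the restriction at the same energy. Then $\|3\omega R\|=1$ and $\|3\omega R_i\|\le1/2$. Let $a\in Q_i$ and $p=\lceil(\log N)^2\rceil$. By Lemma \ref{lem:CT}, $(3\omega R)^jI_a$ is negligible outside $\mathcal B_i$ for all $j\le p$. The resolvent identity then shows that $(3\omega R)^pI_a-(3\omega R_i)^pI_a$ is negligible. Since $\mathbf u_1=(3\omega R)^p\mathbf u_1$, we get $\|I_a\mathbf u_1\|\le2^{-p}+N^{-D}$.

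It remains to show that two distant boxes are unlikely to compete. We use a Gaussian anti-concentration argument in the spirit of \cite{Naz}. Call $i,j$ distant if $\mathcal B_i\cap\mathcal B_j=\emptyset$. Let $X_i^*$ be the maximum of $X_j$ over all $j$ distant from $i$.

The mean of the diagonal entries of $H$ over $\mathcal B_i$ is Gaussian, with standard deviation at least $cM^{-1}r_1^{-d/2}$. It enters $X_i$ additively, and it is independent of the pair formed by the rest of $X_i$ and $X_i^*$. The Gaussian hazard rate at $x$ is at most $C(1+x_+)$. Conditioning on that pair, we therefore get
\[
\PP(0\le X_i-X_i^*\le3\omega)\le C(\log N)\,\omega Mr_1^{d/2}\,\PP(X_i\ge X_i^*)+N^{-D}.
\]
For distant $i,j$, the events $\{X_i\ge X_i^*\}$ and $\{X_j\ge X_j^*\}$ are almost surely disjoint. Each box fails to be distant from only boundedly many others. So $\sum_i\PP(X_i\ge X_i^*)\le C$, and
\[
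\sum_i\PP(0\le X_i-X_i^*\le3\omega)\prec M\omega^{1-d/8}=N^{-\e_1(1-d/8)}.
\]
Thus, with probability at least $1-N^{-\e_1/10}$, every box distant from the one that maximizes $X_i$ has $X_j\le\lambda_1-3\omega$. Then $\mathbf u_1$ is negligible outside a ball of radius $CWr_1\le N^\e L_c$ in $\Z_L^d$. \qed

\end{document}
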